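\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\PSL}{\mathsf{PSL}(2,\mathbb{R})}
\newcommand{\PGL}{\mathsf{PGL}(2,\mathbb{R})}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{On Borel Anosov representations in dimensions $8n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geqslant 1$ we construct a Borel Anosov subgroup of $\SL(8n-1,\R)$ which is the free product of a closed surface group and a non-trivial free group. This answers Sambarino's question in the negative. The first example occurs in dimension $7$, which is the smallest possible.
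\end{abstract}
\maketitle

\section{Introduction}

This note concerns the following question of Andr\'es Sambarino. We show that the answer is negative whenever $d\equiv 7 \pmod 8$.
\medskip

\noindent\textbf{Sambarino's Question:} \emph{Must a word hyperbolic group with a Borel Anosov representation into $\SL(d,\R)$ be virtually free or virtually a surface group?}
\medskip

Anosov representations, defined by Labourie \cite{Lab} and developed by Guichard--Wienhard \cite{GW}, play the role of convex cocompact representations in higher rank. The Borel Anosov condition is the strongest one: it provides an embedding of the Gromov boundary as a set of pairwise transverse full flags, called the limit set. For surface groups, by which we mean fundamental groups of closed hyperbolic surfaces, examples include Hitchin representations, Barbot's representations \cite{Bar}, and the recent representations of Yao--Zhang \cite{YZ} in dimensions divisible by $3$.

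The question has a positive answer for $d=3,4$ by Canary--Tsouvalas \cite{CT}, for $d\equiv 2\pmod 4$ by Tsouvalas \cite{Tso}, and more generally for $d\not\equiv 0,\pm1\pmod 8$ by Dey \cite{Dey}. (Dey's statement omits $d=5$, which is listed as settled in \cite{ER}.) In the remaining dimensions Evans--Riestenberg \cite{ER} found spheres of dimension at least $3$ consisting of pairwise transverse flags, so transversality alone gives no obstruction. To our knowledge the question was open in all of these dimensions. Our main result is the following.

\begin{theorem}\label{main}
Let $S$ be a closed orientable surface of genus at least $2$ and let $n\geqslant1$. There exist a Borel Anosov representation $\rho:\pi_1(S)\rightarrow\SL(8n-1,\R)$, with image in $\SO_0(4n,4n-1)$, and an isotropic full flag which is transverse to every flag in the limit set of $\rho$.
\end{theorem}

Together with the combination theorem of Dey--Kapovich--Leeb \cite{DKL}, this gives the counterexamples.

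\begin{corollary}\label{cor}
For every $n\geqslant 1$ there is a surface group $\Sigma$ such that $\Sigma\ast F_2$ admits a Borel Anosov representation into $\SL(8n-1,\R)$. The image can be taken either inside $\SO_0(4n,4n-1)$ or Zariski dense in $\SL(8n-1,\R)$.
\end{corollary}

We also give a short proof of the positive answer for all $d\not\equiv0,\pm1\pmod 8$. As in the main theorem of \cite{Tso}, the representation is not assumed to be Anosov.

\begin{theorem}\label{obstruction}
Let $\Gamma$ be a word hyperbolic group and $\rho:\Gamma\rightarrow\mathsf{GL}(d,\R)$ a representation, where $d\not\equiv0,\pm1\pmod 8$. If there is a continuous, $\rho$-equivariant, dynamics preserving map from $\partial_\infty\Gamma$ to the space of full flags of $\R^d$, then $\Gamma$ is virtually free or virtually a surface group.
\end{theorem}

In particular, $7$ is the least dimension in which a counterexample exists. We do not settle the question for $d\equiv 0,1\pmod 8$; see Section \ref{other}.

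To prove Theorem \ref{main} we deform the sum of $2n$ copies of a Fuchsian representation into $\SO(2,1)$ and $2n-1$ trivial representations. Its repeated eigenvalues are separated by a second order term. This term is positive for the same reason that length functions are Weil--Petersson convex, and our computation of it is a matrix valued form of the Hessian formulas of Wolpert and Wolf \cite{Wolp,Wolf}. Yao--Zhang \cite{YZ} also use a positive second variation to separate eigenvalues. The eigenvalues near $1$ are controlled by Margulis invariants, which appear as first variations, as in \cite{DZ}. The case $d=7$ is complete after Lemma \ref{seven}.

\section{Background}

In this section we fix notation and collect the facts about dominated splittings, Anosov representations and total positivity that we need.

\subsection{Flags.}
Full flags $\xi,\eta$ of $\R^d$ are \emph{transverse} if $\xi^k\cap\eta^{d-k}=0$ for all $k$. Suppose $\R^d$ carries a symmetric form of signature $(p+1,p)$. A full flag is \emph{isotropic} if $\xi^{d-k}=(\xi^k)^\perp$ for all $k$. Call two $k$-planes \emph{paired} if the form gives a non-degenerate pairing between them. Two isotropic flags are transverse if and only if $\xi^k$ and $\eta^k$ are paired for $1\leqslant k\leqslant p$.

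\subsection{The geodesic flow.}
Let $V=\mathfrak{sl}(2,\R)$, with the adjoint action of $\PGL$ and the form $\ip{u,v}=2\,\mathrm{tr}(uv)$. The matrices
$$H=\tfrac12\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad Y=\tfrac12\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad R=\tfrac12\begin{bmatrix}0&1\\-1&0\end{bmatrix}$$
are orthogonal, with squared norms $1,1,-1$. We have $[H,Y]=R$, $[H,R]=Y$, $[R,Y]=H$ and
\begin{equation}\label{triple}
[[u,v],v']=\ip{v,v'}u-\ip{u,v'}v .
\end{equation}
The null vectors $E_\pm=R\pm Y$ satisfy $[H,E_\pm]=\pm E_\pm$ and $\ip{E_+,E_-}=-2$. Let $K=\mathsf{PSO}(2)$. The element $w=\exp(\pi R)\in K$ sends $H$ to $-H$ and exchanges $E_+$ and $E_-$.

Realize $S=\Gamma\backslash\mathbb H^2$ as the orientation cover of a closed non-orientable hyperbolic surface $S_0=\Gamma_0\backslash\mathbb H^2$. Then
$$X=\Gamma\backslash\PSL=\Gamma_0\backslash\PGL$$
is both the unit tangent bundle of $S$ and the orthonormal frame bundle of $S_0$. We use the flow $\varphi_t(g)=g\exp(-tH)$. A dot denotes the derivative along $\varphi$. The letter $\mu$ always denotes an arbitrary $\varphi$-invariant probability measure on $X$. Estimates for functions on $X$ are in the uniform norm.

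\begin{fact}\label{average}
Let $u$ be a continuous function on $X$ and $\bar u=\frac1T\int_0^Tu\circ\varphi_t\,dt$. Then $u-\bar u$ is the derivative along $\varphi$ of a continuous function. If $\mu(u)\geqslant0$ for all $\mu$ and $\varepsilon>0$, then $\bar u\geqslant-\varepsilon$ for all large $T$.
\end{fact}

\noindent The first assertion is immediate. The second holds because limits of averages over longer and longer orbit segments are invariant measures.

\subsection{Dominated splittings.}
Let $\V$ be a real vector space. A continuous map $M:X\rightarrow\mathfrak{gl}(\V)$ defines the equation $\dot v=Mv$ along orbits. Let $\ell_t(g)$ be its fundamental solution starting at $g$. A continuous invariant splitting $Z_1\oplus\dots\oplus Z_r$ of $X\times\V$ is \emph{dominated} if $|\ell_tv'|/|\ell_tv|$ decays exponentially as $t\rightarrow+\infty$, uniformly for unit vectors $v\in Z_i$ and $v'\in Z_{i+1}$ over the same point.

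We use the \emph{cone criterion} \cite{BG}. Suppose that, for some $T>0$, all the maps $\wedge^k\ell_T(g)$ send the non-zero vectors of a fixed closed properly convex cone into its interior. Then there is a dominated splitting $Z_1\oplus Z_2$ with $\dim Z_1=k$, and $\wedge^kZ_1$ is spanned by a vector in the interior of the cone.

\begin{lemma}\label{reduction}
Suppose that $M_0:X\rightarrow\mathfrak{so}(\V)$ has a dominated splitting $Z_1\oplus\dots\oplus Z_r$ with $Z_i\perp Z_j$ for $i+j\neq r+1$. For every small continuous $A:X\rightarrow\mathfrak{so}(\V)$ there is a unique $U:X\rightarrow\mathfrak{so}(\V)$ with zero diagonal blocks, and with $U,\dot U$ continuous and small, such that the substitution $v=e^Uv'$ changes $M_0+A$ into $M_0+A'$ with $A'$ block diagonal. Both $U$ and $A'$ are analytic in $A$. With $\nabla U=\dot U-[M_0,U]$ we have
\begin{equation}\label{gauge}
A'=A-\nabla U+[A-\tfrac12\nabla U,U]+O(\|A\|^3).
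\end{equation}
In particular, $A'$ is the block diagonal part of $A$ up to $O(\|A\|^2)$.
\end{lemma}

\begin{proof}
The substitution gives $A'=e^{-U}Ae^U-e^{-U}\nabla e^U$. For $i\ne j$ the induced flow on $\mathrm{Hom}(Z_i,Z_j)$ is uniformly contracting or uniformly expanding. Hence $\nabla$ has a bounded inverse on continuous sections with zero diagonal blocks, given by integration over half orbits. Now apply the analytic implicit function theorem to the off-diagonal part of $A'$, and expand the exponentials.
\end{proof}

For a vector $f$ with $\ip{f,f}=-1$ and a vector $a\perp f$, put $J_av=\ip{a,v}f-\ip{f,v}a$. In the next lemma $\V=\R^2\oplus\R f$ has signature $(2,1)$.

\begin{lemma}\label{three}
Let $I$ be a closed arc of the unit circle of length $|I|<\pi$, and let $a:X\rightarrow\R^2-\{0\}$ be continuous with $a/|a|$ in the interior of $I$. Suppose that $M=\delta J_a+O(\delta^2)$ takes values in $\mathfrak{so}(2,1)$. For small $\delta>0$ there is a dominated splitting
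$$\R(f+u^+)\oplus\R\nu\oplus\R(f-u^-),\qquad u^\pm:X\rightarrow I.$$
Here $\nu$ is the unit solution of $\dot\nu=M\nu$ given by
$$\nu=(-m_2,m_1)+\lambda f,\qquad m=\frac{u^++u^-}{1+\ip{u^+,u^-}},\qquad\lambda=\det(m,u^+).$$
Moreover $\ip{m,u^+}=1$, $\ 1\leqslant|m|\leqslant1/\cos(|I|/2)$, $\ \dot m=O(\delta)$, and
\begin{equation}\label{balance}
\mu(a_2m_1)=\mu(a_1m_2)+O(\delta).
\end{equation}
\end{lemma}

\begin{proof}
A null line $\R(f+u)$, $|u|=1$, moves according to $\dot u=\delta(a-\ip{a,u}u)+O(\delta^2)$. At both endpoints of $I$ this vector points strictly into $I$. The same holds for $-I$ in reversed time. The cone criterion for the corresponding equation in $\mathfrak{sl}(2,\R)\cong\mathfrak{so}(2,1)$ gives the splitting. The displayed vector $\nu$ is orthogonal to $f+u^+$ and $f-u^-$, and $|m|^2=1+\lambda^2$. So $\nu$ is a unit section of the middle line, hence a solution. If $u^+$ and $u^-$ make an angle $\vartheta$, then $|m|=1/\cos(\vartheta/2)$. Finally, $\dot\lambda=\delta(a_2m_1-a_1m_2)+O(\delta^2)$ and $\mu(\dot\lambda)=0$.
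\end{proof}

\subsection{Anosov representations.}
A representation $\rho$ of a word hyperbolic group into $\SL(d,\R)$ is \emph{$P_k$-Anosov} if the ratio of the $k$-th and $(k+1)$-st singular values of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. It is \emph{Borel Anosov} if this holds for all $k$. These conditions are open, and they are equivalent to the original conditions on the flat bundle over the geodesic flow \cite{BPS,GW,Lab}. We use the latter in the following form.

A \emph{frame} for $\rho:\Gamma\rightarrow\SL(\V)$ is a continuous map $P:\PSL\rightarrow\SL(\V)$, with $\dot P$ continuous, such that $P(\gamma g)=\rho(\gamma)P(g)$. It trivializes the flat bundle over $X$. Parallel transport becomes $\dot v=Mv$ with $M=-P^{-1}\dot P$, so that $\ell_t(g)=P(\varphi_tg)^{-1}P(g)$.

\begin{fact}\label{anosov}
If $M$ has a dominated splitting into lines $L_1\oplus\dots\oplus L_d$, then $\rho$ is Borel Anosov. The flag $\xi(g)$ given by $\xi^k(g)=P(g)(L_1\oplus\dots\oplus L_k)_g$ is the value of the limit map at the backward endpoint of the orbit of $g$. Thus $\xi$ is constant along orbits and maps $K$ homeomorphically onto the limit set.
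\end{fact}

\begin{theorem}[{\cite[Theorem 1.3]{DKL}, see also \cite[\S6.2]{DK}}]\label{combination}
Let $\Gamma_1,\dots,\Gamma_r$ be residually finite Borel Anosov subgroups of $\SL(d,\R)$. Suppose that for $i\neq j$ every limit flag of $\Gamma_i$ is transverse to every limit flag of $\Gamma_j$. Then there are finite-index subgroups $\Gamma_i'<\Gamma_i$ which generate a Borel Anosov subgroup isomorphic to $\Gamma_1'\ast\dots\ast\Gamma_r'$.
\end{theorem}

\subsection{Total positivity.}\label{tp}
A matrix is \emph{totally positive} if all its minors are positive. By the Cauchy--Binet formula, its product with an invertible matrix with non-negative minors is again totally positive. A direct sum of totally positive matrices has non-negative minors.

Let $\mathcal U$ be the group of lower unipotent matrices. Let $\mathcal U_{>0}$ be the open subset on which all minors that do not vanish identically on $\mathcal U$ are positive. It is invariant under conjugation by positive diagonal matrices and contains the matrix $(1/(i-j)!)_{i\geqslant j}$. If $u_1,u_2\in\mathcal U_{>0}$ and $a$ is positive diagonal, then $u_1au_2^t$ is totally positive. See \cite{Lus,Pin}.

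\section{A family of deformations}

For $N,N'\geqslant0$ let $\V=(V\otimes\R^N)\oplus\R^{N'}$. Here $\R^N$ is positive definite with orthonormal basis $(e_i)$, and $\R^{N'}$ is negative definite with orthonormal basis $(f_k)$. Let $\tau$ denote the action of $\PGL$, and of its Lie algebra, through the factor $V$. The eigenspaces of $\tau(H)$ are
$$W_\pm=E_\pm\otimes\R^N,\qquad W_0=(H\otimes\R^N)\oplus\R^{N'}.$$
Write $E_i=E_+\otimes e_i$ and $H_i=H\otimes e_i$. A symmetric $N\times N$ matrix $B$ and an $N\times N'$ matrix $C$ define an equivariant linear map $\Phi=\Phi_{B,C}:V\rightarrow\mathfrak{so}(\V)$ by
$$\Phi(u)(v\otimes e)=[u,v]\otimes Be+\ip{u,v}C^te,\qquad\Phi(u)f=u\otimes Cf.$$
A direct computation with \eqref{triple} gives
\begin{equation}\label{bracket}
[\Phi(u),\Phi(v)]=\Psi([u,v]),\qquad\text{where }\Psi=\Phi_{B^2+CC^t,\,2BC}.
\end{equation}
We write $O_3$ for terms of order at least three in $(B,C)$.

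\begin{proposition}\label{family}
There are continuous functions $x$ and $h>0$ on $X$ with the following property. To every sufficiently small pair $(B,C)$ one can assign a representation $\rho:\Gamma\rightarrow\SO_0(\V)$ and a frame $P$ with values in $\SO_0(\V)$ such that:
\smallskip

\noindent\textup{(i)} $M=-P^{-1}\dot P$ preserves $W_+,W_0,W_-$, and $P(1)=\mathrm{Id}$, $P(w)=\tau(w)$.
\smallskip

\noindent\textup{(ii)} $M$ and the restrictions of $P$ to compact sets are analytic in $(B,C)$ for the uniform norm, and
$$M=\tau(H)+x\,\Phi(H)+h\,\Psi(H)+O_3.$$

\noindent\textup{(iii)} The assignment commutes with direct sums of pairs and with the action of $\mathsf O(N)\times\mathsf O(N')$.
\end{proposition}

\begin{proof}
Let $\omega=\omega_1H+\omega_2Y+\omega_3R$ be the Maurer--Cartan form on $X$, so that
$$d\omega_1+\omega_3\wedge\omega_2=d\omega_2+\omega_1\wedge\omega_3=d\omega_3+\omega_1\wedge\omega_2=0.$$
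For a $\PGL$-module $Z$, forms on $S_0$ with values in the associated flat bundle are the horizontal $\mathsf{PO}(2)$-equivariant $Z$-valued forms on $X$. Their differential is $D=d+\omega\wedge{}$, where $\omega$ acts through $Z$.
\smallskip

\emph{Step 1: a solution to second order.} Choose a non-zero traceless symmetric Codazzi tensor on $S_0$, that is, the real part of a holomorphic quadratic differential on $S$ which is real for the deck involution. Its matrix $\left[\begin{smallmatrix}x&z\\z&-x\end{smallmatrix}\right]$ in an orthonormal frame defines functions $x,z$ on $X$. Put
$$\theta=(x\omega_1+z\omega_2)H+(z\omega_1-x\omega_2)Y.$$
The $H$ and $Y$ components of $D\theta$ vanish by the Codazzi equation, and the $R$ component vanishes by symmetry of the tensor. Also $\theta\wedge\theta=-(x^2+z^2)\,\omega_1\wedge\omega_2\,R$.

Let $\phi$ be the solution of $2\phi-\Delta\phi=x^2+z^2$ on $S_0$, where $\Delta=\mathrm{div}\,\mathrm{grad}$. By the strong maximum principle, $\phi>0$. Write $d\phi=\phi_1\omega_1+\phi_2\omega_2$ and put
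$$\theta'=\phi\,\omega_1H+\phi\,\omega_2Y+(\phi_2\omega_1-\phi_1\omega_2)R.$$
The structure equations give $D\theta'=(2\phi-\Delta\phi)\,\omega_1\wedge\omega_2\,R=-\theta\wedge\theta$. By \eqref{bracket}, the form $\Theta_0=\Phi(\theta)+\Psi(\theta')$ satisfies $D\Theta_0+\Theta_0\wedge\Theta_0=O_3$.
\smallskip

\emph{Step 2: a flat connection.} The module $\mathfrak{so}(\V)\cong\wedge^2\V$ is a sum of copies of $\R$, $V$ and $\mathrm{Sym}^2_0V$. If $Z$ is one of these, its twist by the orientation character is a non-trivial irreducible $\Gamma_0$-module. So $H^2(S_0,Z)=0$ by Poincar\'e duality. By Hodge theory, $D$ has a right inverse $\mathcal R$ on $Z$-valued $2$-forms which is bounded for the $C^{2,1/2}$ norm. Extend $\mathcal R$ componentwise to sums of these modules. It then commutes with all equivariant linear maps.

The equation $\Theta=\Theta_0-\mathcal R(D\Theta_0+\Theta\wedge\Theta)$ has a unique small solution. It is analytic in $(B,C)$ and satisfies $\Theta=\Theta_0+O_3$ and $D\Theta+\Theta\wedge\Theta=0$. Hence $\tau(\omega)+\Theta$ is a flat connection form. Its pullback to $\PSL$ agrees with $\tau(\omega)$ on the cosets of $K$, so it has no holonomy. It therefore equals $F^{-1}dF$ for a map $F:\PSL\rightarrow\SO_0(\V)$ with $F(1)=\mathrm{Id}$. This map satisfies $F(\gamma gk)=\rho(\gamma)F(g)\tau(k)$ for $\gamma\in\Gamma$ and $k\in K$, where $\rho$ is a representation. Moreover
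$$-F^{-1}\dot F=\tau(H)+\Phi(xH+zY)+\Psi(\phi H+\phi_2R)+O_3.$$

\emph{Step 3: the frame.} Apply Lemma \ref{reduction} to $M_0=\tau(H)$ and the splitting $W_+\oplus W_0\oplus W_-$. The function $r=-\frac12\int_\R e^{-|t|}z\circ\varphi_t\,dt$ solves $\ddot r-r=z$. So $\nabla\Phi(\dot rY+rR)=\Phi(zY)$, and $\Phi(\dot rY+rR)$ is the first order term of $U$. By \eqref{gauge} and \eqref{bracket}, the frame $Fe^U$ gives the block diagonal equation with matrix
$$\tau(H)+x\,\Phi(H)+(\phi-\tfrac12zr)\Psi(H)+O_3.$$
Now $-zr=r^2+\dot r^2-\frac{d}{dt}(r\dot r)$. Hence the frame $P=Fe^U\exp(-\frac12r\dot r\,\Psi(H))$ satisfies (ii) with
$$h=\phi+\tfrac12(r^2+\dot r^2)>0.$$

Right multiplication by $w$ reverses the flow, and $\tau(w)$ exchanges $W_+$ and $W_-$. The uniqueness of $U$ gives $U(gw)=\tau(w)^{-1}U(g)\tau(w)$. Since $z(gw)=z(g)$, the function $r\dot r$ changes sign under $w$, as does $\Psi(H)$ under conjugation by $\tau(w)$. So $P(gw)=P(g)\tau(w)$. Replacing $P$ by $P(1)^{-1}P$ and conjugating $\rho$ accordingly gives (i). Part (iii) follows from the naturality of $\mathcal R$ and the uniqueness of $\Theta$ and $U$.
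\end{proof}

From now on $n$ is fixed, $N\leqslant 2n$, $N'=N-1$ and
$$B=\mathrm{diag}(b_1,\dots,b_N),\qquad Cf_k=c_k(e_k+e_{k+1}).$$
Thus $\V$ has signature $(2N,2N-1)$. The parameters $(b,c)$ lie in a fixed small neighbourhood of $0$, in which $W_+\oplus W_0\oplus W_-$ is dominated and the next two lemmas hold. By (iii), changing the sign of $c_k$ conjugates $P$ and $M$ by the reflection in $f_k$. If $c_k=0$, they split as the direct sum of the objects for the indices up to $k$, the trivial objects on $\R f_k$, and the objects for the remaining indices.

\begin{lemma}\label{linear}
There are continuous functions $y_s$ on $X$, analytic in $s$ and with $\partial_sy_s>0$ for small $s$, such that the following holds. At $c_k=0$ we have $\partial M/\partial c_k=J_\chi$ with respect to $f=f_k$, where $\chi$ takes values in $W_0\cap f_k^\perp$ and
$$\chi=y_{b_k}H_k+y_{b_{k+1}}H_{k+1}+O(|c|).$$
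\end{lemma}

\begin{proof}
The derivative anticommutes with the reflection in $f_k$ and preserves $W_0$, so it has the form $J_\chi$. For $N=N'=1$ and $B=s$, the same argument shows that the derivative of $M$ with respect to $C$ at $C=0$ is $J_{y_sH_1}$ for some function $y_s$. By (ii), $y_s=x+2sh+O(s^2)$. In general, the derivative at $C=0$ is the sum of the contributions of the single entries of $C$. By (iii), each of these is computed by the case $N=N'=1$.
\end{proof}

Let $\ell^+_t$ be the matrix of $\ell_t|_{W_+}$ in the basis $(E_i)$.

\begin{lemma}\label{positive}
There is $T_0>0$ such that $\ell^+_{T_0}(g)$ is totally positive for all $g\in X$, whenever $(b,c)$ is small and all $c_k\neq0$. If $N=2$, all its entries are at least a fixed positive multiple of $c_1^2$.
\end{lemma}

\begin{proof}
The matrix $\ell=e^{-T}\ell_T^+$ is the fundamental solution for $Q=M|_{W_+}-\mathrm{Id}$. For $i\leqslant j$ put $\pi_{ij}=\pi_{ji}=\prod_{i\leqslant k<j}c_k^2$. The entry $Q_{ij}$ is even in each $c_k$ and vanishes when $\pi_{ij}$ does. So $Q_{ij}/\pi_{ij}$ is analytic. By (ii),
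$$Q=xB+h(B^2+CC^t)+O_3.$$
Hence at the origin $Q_{ij}/\pi_{ij}$ equals $0$ if $i=j$ and $h$ if $|i-j|=1$.

Let $\Pi=\mathrm{diag}(\pi_{11},\dots,\pi_{1N})$. As $(b,c)\rightarrow0$, the matrix $\Pi^{-1}Q\Pi$ converges uniformly to a strictly lower triangular matrix whose subdiagonal entries all equal $h$. So for fixed $T$ the matrix $\Pi^{-1}\ell\,\Pi$ converges uniformly to some $u_1(g,T)\in\mathcal U$. Expanding in iterated integrals, for $i>j$ and $T\geqslant1$ we get
$$(u_1)_{ij}=\frac{h_T^{\,i-j}}{(i-j)!}+O(T^{i-j-1}),\qquad h_T=\int_0^Th(\varphi_tg)\,dt\geqslant T\min h.$$
After conjugation by a positive diagonal matrix, $u_1$ tends uniformly to $(1/(i-j)!)$ as $T\rightarrow\infty$. Thus $u_1\in\mathcal U_{>0}$ for large $T$. In the same way $\Pi\,\ell\,\Pi^{-1}$ converges to $u_2^t$, with $u_2\in\mathcal U_{>0}$ for large $T$. Fix such a time $T=T_0$.

The Gauss decomposition is continuous and commutes with diagonal conjugation. As $X$ is compact, for small $(b,c)$ we obtain $\ell=u_1'a(u_2')^t$ with $a$ positive diagonal and $u_1',u_2'\in\mathcal U_{>0}$. So $\ell$ is totally positive. For $N=2$, the diagonal entries of $\ell$ tend to $1$, and the other entries divided by $c_1^2$ tend to $h_{T_0}$.
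\end{proof}

By the cone criterion, if all $c_k\neq0$ then $W_+$ has a dominated splitting $L_1\oplus\dots\oplus L_N$, and each $L_1\oplus\dots\oplus L_k$ has positive Pl\"ucker coordinates. By duality $W_-$ also has a dominated splitting into lines.

\section{Proof of the main result}

It remains to split $W_0$ and to find the transverse flag. Call a parameter $(b,c)$ with all $c_k>0$ \emph{good} if $W_0$ has a dominated splitting into lines, and there is a basis $\eta_1,\dots,\eta_{2N-1}$ of a maximal isotropic subspace of $\V$ with the following two properties. We write $\eta^j$ for the span of $\eta_1,\dots,\eta_j$.
\smallskip

\noindent(G1) For some $T\in T_0\mathbb N$, the matrix $\G(g)=\big(-\ip{P(g)E_i,\eta_j}\big)_{i,j\leqslant N}$ is totally positive for all $g\in\varphi_{-T}K$.
\smallskip

\noindent(G2) The planes $\xi^j(g)$ and $\eta^j$ are paired for all $g\in K$ and $N<j\leqslant2N-1$.
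\smallskip

\noindent Note that
\begin{equation}\label{transport}
\G(\varphi_{-T}g)=\ell_T^+(\varphi_{-T}g)^t\,\G(g),
\end{equation}
so (G1) persists when $T$ is increased by a multiple of $T_0$. By the Cauchy--Binet formula and the positivity of the Pl\"ucker coordinates, (G1) implies that $\xi^j(g)$ and $\eta^j$ are paired for $j\leqslant N$. By Fact \ref{anosov}, a good parameter therefore gives a Borel Anosov representation together with an isotropic flag transverse to its limit set.

\begin{lemma}\label{seven}
Let $N=2$ and fix $b_1<b_2$. Then $(b,c)$ is good for all sufficiently small $c=c_1>0$.
\end{lemma}

\begin{proof}
Write $f=f_1$. On $W_0=(H\otimes\R^2)\oplus\R f$ the matrix $M$ vanishes for $c=0$. By Lemma \ref{linear} it equals $cJ_a+O(c^2)$, where $a=(y_{b_1},y_{b_2})$. Since $a_2>a_1$ on the compact space $X$, the directions of $a$ lie in the interior of a closed arc $I$ contained in the open half circle $\{u_2>u_1\}$. Lemma \ref{three} splits $W_0$, and
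\begin{equation}\label{xi3}
\xi^3(g)=P(g)\big(W_+\oplus\R(f+H\otimes u)\big)\qquad\text{for some }u\in I.
\end{equation}
As $|I|<\pi$, there is a unit vector $v\in\R^2$ whose rotations $\mathrm{Rot}_\vartheta v$, $0\leqslant\vartheta\leqslant\pi$, all lie outside $I$. The vectors
$$\eta_1=E_+\otimes e_1+E_-\otimes e_2,\qquad\eta_2=E_+\otimes e_2-E_-\otimes e_1,\qquad\eta_3=f+H\otimes v$$
span an isotropic subspace.

We first compute at $c=0$, where $P=P_1\oplus P_2\oplus1$. By Fact \ref{anosov} for $N=1$, the map $g\mapsto\R P_i(g)E_+$ is a homeomorphism from $K$ onto the circle of null lines of $V$. It sends $1$ to $\R E_+$ and $w$ to $\R E_-$. By continuity its orientation does not depend on $b_i$. So for $g\neq w$ the vector $P_i(g)E_+$ is a positive multiple of
$$E(t_i)=E_++2t_iH+t_i^2E_-,\qquad\text{with }t_1t_2\geqslant0.$$
Also $P_i(g)H\equiv H+t_iE_-$ modulo $E(t_i)$, since both are unit vectors orthogonal to $E(t_i)$ and they agree at $g=1$. The plane on the right of \eqref{xi3} is thus spanned by $E(t_1)\otimes e_1$, $E(t_2)\otimes e_2$ and $f+\sum_iu_i(H+t_iE_-)\otimes e_i$. The determinant of the pairing of these vectors with $\eta_1,\eta_2,\eta_3$ is
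$$\det\begin{bmatrix}-2t_1^2&2&2t_1v_1\\-2&-2t_2^2&2t_2v_2\\-2t_1u_1&-2t_2u_2&\ip{u,v}-1\end{bmatrix}=4(1+t_1^2t_2^2)\big(\ip{u,\mathrm{Rot}_\vartheta v}-1\big),$$
where $\vartheta=2\arctan(t_1t_2)\in[0,\pi)$. This is non-zero for $u\in I$. At $g=w$ the plane is $W_-\oplus\R(f-H\otimes u)$, which is paired with $\eta^3$ because $u\neq-v$. Since $K\times I$ is compact, (G2) holds for small $c$.

For (G1), note that at $c=0$ we have on $K$
$$\G=\begin{bmatrix}p_1&-q_1\\q_2&p_2\end{bmatrix},\qquad p_i=-\ip{P_iE_+,E_+}\geqslant0,\quad q_i=-\ip{P_iE_+,E_-}\geqslant0.$$
Here $p_i$ vanishes only at $1$, and $q_i$ only at $w$. So for small $c$ both $\det\G$ and $\max(\G_{11},\G_{21})$ are bounded below on $K$ by a positive constant.

By Proposition \ref{family} (i), $\G_{11}(1)=0$ and $\G_{21}(w)=0$ for \emph{every} $c$. As $\G$ is even and analytic in $c$, we have $\G_{11}=p_1+c^2p'+O(c^4)$, where $p'$ is continuous and $p'(1)=0$. Near $1$ the function $p'$ is small, and away from $1$ the function $p_1$ is bounded below. Hence $\G_{11}\geqslant-o(c^2)$ uniformly on $K$. Likewise $\G_{21}\geqslant-o(c^2)$.

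The entries of $\ell^+_{T_0}$ are bounded, and by Lemma \ref{positive} they are at least a positive multiple of $c^2$. So by \eqref{transport}, for small $c$ the first column and the determinant of $\G$ are positive on $\varphi_{-T_0}K$. Adding a large multiple of $\eta_1$ to $\eta_2$ makes the second column positive too, and does not change the flag. This proves (G1).
\end{proof}

This proves Theorem \ref{main} for $n=1$. For general $n$ we join $n$ of these blocks in a chain. Fix small numbers $s_1<\dots<s_n$ and $\kappa>0$ with $y_{s_{k+1}}-y_{s_k}\geqslant\kappa$ for all $k$. Put
$$b_{2k-1}=s_k,\qquad b_{2k}=s_k+\beta.$$
The letter $\Lambda$ denotes a constant which may change from line to line, but is independent of $\beta$, $c$ and $\mu$. The small number $\beta>0$ is fixed before the $c_k$ are chosen. The constants in $O(c)$ and $O(\delta)$ may depend on all earlier choices, but not on $\mu$. For $\nu\in W_0$ we write $\nu_i=\ip{\nu,H_i}$.

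The next lemma estimates the Margulis invariants of one block. They are almost non-negative, and they can be small only when $\mu(y_s)$ is small. This cannot happen for two different blocks at once.

\begin{lemma}\label{margulis}
Let $N=2$ and $b=(s,s+\beta)$ with $s\in\{s_1,\dots,s_n\}$. For small $c>0$ the middle line of $W_0$ is spanned by a unit solution $\nu$, bounded independently of $c$, such that for all $\mu$
$$|\mu(y_s\nu_1+y_{s+\beta}\nu_2)|\leqslant\beta,\qquad\tfrac12|\mu(y_s)|-\Lambda\beta\leqslant\mu(y_{s+\beta}\nu_2)\leqslant\Lambda.$$
\end{lemma}

\begin{proof}
Take $a$ and $I$ as in the previous proof, and $u^\pm,m,\lambda,\nu$ as in Lemma \ref{three}. The arc $I$ does not depend on $c$, so $\nu$ is bounded. The first inequality follows from \eqref{balance}.

Use the orthonormal basis $\mathbf e=(1,1)/\sqrt2$, $\mathbf e'=(-1,1)/\sqrt2$ and write
$$a=\alpha\mathbf e+\alpha'\mathbf e',\qquad m=\sigma\mathbf e+\sigma'\mathbf e',\qquad u^\pm=(\tanh p^\pm)\,\mathbf e+(\cosh p^\pm)^{-1}\mathbf e'.$$
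Then $|\alpha-\sqrt2y_s|\leqslant\Lambda\beta$ and $0<\alpha'\leqslant\Lambda\beta$. The formula for $m$ gives $\sigma=\tanh\frac{p^++p^-}{2}$, so $|\sigma|<1$. Put $p=p^+$. From $\ip{m,u^+}=1$ and $\lambda=\det(m,u^+)$ we get
$$\sigma'=\cosh p-\sigma\sinh p>0,\qquad\lambda=\sigma\cosh p-\sinh p.$$
The equations of motion of $u^+$ and $\nu$ give
$$\dot p=c(\alpha-\alpha'\sinh p)+O(c^2),\qquad\dot\sigma=c\,\alpha'\lambda+O(c^2).$$
Let $\psi=a_2\nu_2-a_1\nu_1=\alpha\sigma-\alpha'\sigma'$. Then $\psi\leqslant|\alpha|\leqslant\Lambda$, and
$$\psi-\alpha+\frac1c\frac{d}{dt}\big((1-\sigma)p\big)=-\alpha'\big[\sigma'+(1-\sigma)\sinh p+p\lambda\big]+O(c).$$
For fixed $p$ the bracket is an affine function of $\sigma$. At $\sigma=1$ it equals $(1+p)e^{-p}\leqslant1$. At $\sigma=-1$ it equals $(2-p)e^p-e^{-p}\leqslant e$. Integrating, we find $\mu(\psi)\geqslant\mu(\alpha)-\Lambda\beta$ for small $c$.

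The formulas for $\sigma',\lambda,\dot p,\dot\sigma$ and $\psi$ are preserved when $\alpha,p,\sigma,\lambda$ all change sign. So also $\mu(\psi)\geqslant-\mu(\alpha)-\Lambda\beta$. Since $|2\mu(a_2\nu_2)-\mu(\psi)|\leqslant\beta$, the lemma follows.
\end{proof}

\begin{proposition}\label{chain}
Let $\beta$ be small enough, $1\leqslant k\leqslant n$ and $N=2k$. There are arbitrarily small $c\in\R_{>0}^{2k-1}$ such that $(b_1,\dots,b_{2k};c)$ is good and the middle line of $W_0$ is spanned by a unit solution $\nu$, bounded independently of $c$, which satisfies for all $\mu$
\begin{equation}\label{induction}
2^{-k}\max\{0,-\mu(y_{s_k})\}-\Lambda\beta\leqslant\mu(y_{b_{2k}}\nu_{2k})\leqslant\Lambda.
\end{equation}
\end{proposition}

\begin{proof}
Lemmas \ref{seven} and \ref{margulis} give the case $k=1$. Assume the statement for some $k<n$ and let $N=2k+2$. We take $c=(c',\delta,c'')$. The vector $c'$ is given by the inductive hypothesis, $c''=c_{2k+1}$ is chosen next, and $\delta=c_{2k}$ is chosen last. Put $f=f_{2k}$. At $\delta=0$ everything splits along $\V=\V'\oplus\R f\oplus\V''$, where $\dim\V'=8k-1$ and $\dim\V''=7$. Primes refer to these summands. Lemmas \ref{seven} and \ref{margulis} apply to $\V''$.
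\smallskip

\emph{Step 1: the splitting of $W_0$.} The line $L'_{4k-1}$ is uniformly expanded, while $M''=O(c'')$ on $W_0''$. So for $c''$ small and $\delta=0$ the splitting
$$W_0=L'_{2k+1}\oplus\dots\oplus L'_{4k-1}\oplus L_3''\oplus Z\oplus L_5''\oplus L'_{4k+1}\oplus\dots\oplus L'_{6k-1}$$
is dominated. Here $Z$ is spanned by the orthonormal solutions $\nu',-\nu'',f$, which we use as a basis. Apply Lemmas \ref{reduction} and \ref{linear}. For small $\delta$, after a substitution of the form $\mathrm{Id}+O(\delta)$, this splitting is still invariant and dominated. The equation on $Z$ has matrix
$$\delta J_{\hat a}+O(\delta^2),\qquad\hat a=\big(\ip{\chi,\nu'},-\ip{\chi,\nu''}\big).$$
The sections $\nu',\nu''$ are bounded independently of $c',c''$. So we may assume that $c',c''$ were chosen so small that
$$|\hat a_1-y_{b_{2k}}\nu'_{2k}|\leqslant\beta,\qquad|\hat a_2+y_{b_{2k+1}}\nu''_{2k+1}|\leqslant\beta.$$

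Put $\psi=y_{b_{2k+2}}\nu''_{2k+2}$. Let bars denote averages over a long time $T$, and let $a$ be the average of $\hat a$. By \eqref{induction}, Lemma \ref{margulis} and Fact \ref{average}, we can fix $T$ so that everywhere on $X$
\begin{gather*}
2^{-k}\max\{0,-\bar y_{s_k}\}-\Lambda\beta\leqslant a_1\leqslant\Lambda,\\
2^{-k}|\bar y_{s_{k+1}}|-\Lambda\beta\leqslant a_2\leqslant\Lambda,\qquad|\bar\psi-a_2|\leqslant\Lambda\beta.
\end{gather*}
Since $\bar y_{s_{k+1}}-\bar y_{s_k}\geqslant\kappa$, it follows that
\begin{equation}\label{quadrant}
a_1+a_2\geqslant2^{-k}\kappa-\Lambda\beta,\qquad\min(a_1,a_2)\geqslant2^{-k}\max\{0,-\bar y_{s_{k+1}}\}-\Lambda\beta.
\end{equation}
So for small $\beta$ the directions of $a$ lie in the interior of the arc $I$ obtained by extending the positive quarter circle by $\Lambda\beta$ at both ends, and $|I|\leqslant2\pi/3$.

By Fact \ref{average}, $\hat a-a=\dot q$ for a continuous $q:X\rightarrow\R^2$. The substitution $\exp(\delta J_q)$ changes the matrix on $Z$ into $\delta J_a+O(\delta^2)$. Lemma \ref{three} now splits $Z$, and hence $W_0$, into lines.
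\smallskip

\emph{Step 2: the estimate.} Let $m,\lambda$ be given by Lemma \ref{three}. Then $m$ lies in the cone over $I$ and $1\leqslant|m|\leqslant2$. So $m_1,m_2\geqslant-\Lambda\beta$ and $m_1+m_2\geqslant1-\Lambda\beta$. As $-\Lambda\beta\leqslant a_i\leqslant\Lambda$, this gives
\begin{equation}\label{min}
\min(a_1,a_2)-\Lambda\beta\leqslant m_1a_2+m_2a_1\leqslant\Lambda.
\end{equation}
Changing the sign of the solution in Lemma \ref{three}, we see that the new middle line is spanned by a unit solution
$$\nu=m_2\nu'+m_1\nu''-\lambda f+O(\delta).$$
For $\delta$ small, it is bounded independently of $c$, and $y_{b_{2k+2}}\nu_{2k+2}=m_1\psi+O(\delta)$. Since $\psi-\bar\psi$ is a derivative and $\dot m_1=O(\delta)$, integration by parts gives $\mu(m_1\psi)=\mu(m_1\bar\psi)+O(\delta)$. Together with \eqref{balance}, this shows that for small $\delta$
$$\big|\mu(y_{b_{2k+2}}\nu_{2k+2})-\tfrac12\mu(m_1a_2+m_2a_1)\big|\leqslant\Lambda\beta.$$
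Now \eqref{quadrant} and \eqref{min} give \eqref{induction} for $k+1$.
\smallskip

\emph{Step 3: the flag.} Let $(\eta'_j)$ and $(\eta''_j)$ be the bases for the two good summands. Fix a totally positive $N\times N$ matrix $A$ and put
\begin{align*}
(\eta_1,\dots,\eta_N)&=(\eta'_1,\dots,\eta'_{2k},\eta''_1,\eta''_2)A,\\
(\eta_{N+1},\dots,\eta_{2N-2})&=(\eta'_{2k+1},\dots,\eta'_{4k-1},\eta''_3).
\end{align*}
At $\delta=0$ we have $\G=(\G'\oplus\G'')A$. By subsection \ref{tp}, this is totally positive on $\varphi_{-T}K$ for some $T\in T_0\mathbb N$. So (G1) holds for small $\delta$. For $N<j\leqslant2N-2$, as $\delta\rightarrow0$ the plane $\xi^j$ converges uniformly on $K$ to $\xi'^{\,j-2}\oplus\xi''^{\,2}$, or to $\xi'^{\,4k-1}\oplus\xi''^{\,3}$ if $j=2N-2$. These limits are paired with $\eta^j$, so (G2) holds for these $j$.

It remains to choose $\eta_{2N-1}$. For $g\in K$, there is a unique vector $\tilde\nu'(g)$ in $P'(g)\nu'(g)+\xi'^{\,4k-1}(g)$ orthogonal to $\eta'^{\,4k-1}$. It is a unit vector. The orthogonal complement of $\eta'^{\,4k-1}$ in $\V'$ is one-dimensional modulo $\eta'^{\,4k-1}$, and $K$ is connected. So $\zeta'=\tilde\nu'(1)$ satisfies $\ip{\tilde\nu'(g),\zeta'}=1$ for all $g\in K$. Define $\tilde\nu''$ and $\zeta''$ in the same way, starting from $-\nu''$. The vector
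$$\eta_{2N-1}=f-(\zeta'+\zeta'')/\sqrt2$$
is null and orthogonal to the other $\eta_j$. By Step 1, for small $\delta$ the plane $\xi^{2N-1}(g)$ is uniformly close to one of the planes
$$\xi'^{\,4k-1}(g)\oplus\xi''^{\,3}(g)\oplus\R\big(f+u_1\tilde\nu'(g)+u_2\tilde\nu''(g)\big),\qquad u\in I.$$
The last generator is orthogonal to $\eta^{2N-2}$, and its product with $\eta_{2N-1}$ is $-1-(u_1+u_2)/\sqrt2<0$. So all these planes are paired with $\eta^{2N-1}$. By compactness of $K\times I$, (G2) holds for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{chain} with $k=n$ gives a good parameter for $N=2n$. The space $\V$ then has signature $(4n,4n-1)$. As observed after \eqref{transport}, the corresponding representation is Borel Anosov, and the isotropic flag defined by the $\eta_j$ is transverse to its limit set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
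Let $\rho$ be as in Theorem \ref{main}. It is faithful, since its kernel is finite and $\pi_1(S)$ is torsion free. The isotropic flags transverse to its limit set form a non-empty open set. Transversality to a given flag is an open and dense condition, so this set contains four pairwise transverse flags. They are the attracting and repelling flags of two elements $g_1,g_2\in\SO_0(4n,4n-1)$, each having eigenvalues of distinct moduli.

Theorem \ref{combination}, applied to $\rho(\pi_1(S))$, $\ip{g_1}$ and $\ip{g_2}$, gives a Borel Anosov subgroup isomorphic to $\Sigma\ast F_2$, where $\Sigma$ has finite index in $\pi_1(S)$. Pairs generating a Zariski dense subgroup are dense in $\SL(8n-1,\R)^2$ by \cite[Theorem 4.1]{BGGT}. Since the Anosov condition is open, a small deformation of the factor $F_2$ gives a Zariski dense example.
\end{proof}

The group $\Sigma\ast F_2$ contains a surface group and has infinitely many ends. So it is neither virtually free nor virtually a surface group.

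\section{Other dimensions}\label{other}

In this section $\Gamma$ is any word hyperbolic group. A map $\xi$ from $\partial_\infty\Gamma$ to the space of full flags is \emph{dynamics preserving} if, for every $\gamma$ of infinite order, the eigenvalues of $\rho(\gamma)$ have distinct moduli and $\xi(\gamma^+)$ is its attracting flag. The idea of exchanging two points along a circle in the proof below is Dey's \cite{Dey}. We detect the exchange by lifting Bruhat cells to the spin group, a tool used for instance in \cite{AS}.

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $\mathcal P\subset\partial_\infty\Gamma$ be the dense set of fixed points of infinite order elements. If $p=\gamma^-\in\mathcal P$ and $p'\neq p$, then $\rho(\gamma^j)\xi(p')$ converges to $\xi(\gamma^+)$, which is transverse to $\xi(p)$. As $\rho(\gamma)$ fixes $\xi(p)$, the flag $\xi(p')$ is transverse to $\xi(p)$.

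Suppose that $\Gamma$ is neither virtually free nor virtually a surface group. By \cite{Dun} it has a one-ended quasiconvex subgroup $\Delta$. The boundary $\partial_\infty\Delta$ is locally path connected and contains a circle $\mathcal C$; see \cite{BK}. A hyperbolic group whose boundary is a circle is virtually a surface group \cite{Gab}, so there is a point $p_0\in\mathcal P-\mathcal C$. Choose $p_1,p_2,p_3\in\mathcal P\cap\partial_\infty\Delta$ close to three distinct points of $\mathcal C$. Any two of them are joined by a path which avoids the third and $p_0$. Moving one point at a time, we obtain a path of pairs
$$(p_1,p_2)\rightsquigarrow(p_1,p_3)\rightsquigarrow(p_2,p_3)\rightsquigarrow(p_2,p_1).$$
One of the two points is always in $\mathcal P$. So along this path the two flags are transverse to each other and to $\xi(p_0)$.

Choose coordinates in which the lower unipotent group $\mathcal U$ fixes $\xi(p_0)$. The two flags are the images of the standard flag under continuous paths $u_t,u_t'\in\mathcal U$, $0\leqslant t\leqslant1$. Then $g_t=u_t^{-1}u_t'$ lies in the open Bruhat cell, and $g_1=g_0^{-1}$. There is a unique decomposition $g_t=n_ta_tzn_t'$, with $n_t,n_t'$ upper unipotent, $a_t$ positive diagonal and $z\in\SO(d)$ antidiagonal. By continuity $z$ does not depend on $t$.

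The group $\mathcal U$ and the group of upper triangular matrices with positive diagonal lift isomorphically to the connected double cover of $\SL(d,\R)$. For these lifts we have $\tilde g_t=\tilde n_t\tilde a_t\tilde z\tilde n_t'$, where $\tilde z\in\mathsf{Spin}(d)$ again does not depend on $t$. Since $\tilde g_1=\tilde g_0^{-1}$, uniqueness of the decomposition gives $\tilde z=\tilde z^{-1}$.

So $z$ is an involution. If its $(-1)$-eigenspace has dimension $2k$, then $\tilde z^2=(-1)^k$, and therefore $k$ is even. As $z$ is antidiagonal, $d-4k=\mathrm{tr}(z)\in\{0,\pm1\}$. Hence $d\equiv0,\pm1\pmod8$, a contradiction.
\end{proof}

Adding one or two trivial summands to the orthogonal examples of Corollary \ref{cor} gives representations of $\Sigma\ast F_2$ into $\SL(8n,\R)$ and $\SL(8n+1,\R)$. They are $P_k$-Anosov for every $k\leqslant4n-1$, but not for $k=4n$. We do not know whether this last gap can be obtained as well, and Sambarino's question remains open for $d\equiv0,1\pmod8$.

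\begin{thebibliography}{99}

\bibitem{AS} E. Alves and N. Saldanha, ``On the homotopy type of intersections of two real Bruhat cells,'' {\em Int. Math. Res. Not.} (2023).

\bibitem{Bar} T. Barbot, ``Three-dimensional Anosov flag manifolds,'' {\em Geom. Topol.} {\bf 14}(2010), 153--191.

\bibitem{BG} J. Bochi and N. Gourmelon, ``Some characterizations of domination,'' {\em Math. Z.} {\bf 263}(2009), 221--231.

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, ``Anosov representations and dominated splittings,'' {\em J. Eur. Math. Soc.} {\bf 21}(2019), 3343--3414.

\bibitem{BK} M. Bonk and B. Kleiner, ``Quasi-hyperbolic planes in hyperbolic groups,'' {\em Proc. Amer. Math. Soc.} {\bf 133}(2005), 2491--2494.

\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, ``Strongly dense free subgroups of semisimple algebraic groups,'' {\em Israel J. Math.} {\bf 192}(2012), 347--379.

\bibitem{CT} R. Canary and K. Tsouvalas, ``Topological restrictions on Anosov representations,'' {\em J. Topol.} {\bf 13}(2020), 1497--1520.

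\bibitem{DZ} J. Danciger and T. Zhang, ``Affine actions with Hitchin linear part,'' {\em Geom. Funct. Anal.} {\bf 29}(2019), 1369--1439.

\bibitem{Dey} S. Dey, ``On Borel Anosov subgroups of $\mathrm{SL}(d,\R)$,'' {\em Geom. Topol.} {\bf 29}(2025), 171--192.

\bibitem{DK} S. Dey and M. Kapovich, ``Klein--Maskit combination theorem for Anosov subgroups: free products,'' {\em Math. Z.} {\bf 305}(2023), article 35.

\bibitem{DKL} S. Dey, M. Kapovich and B. Leeb, ``A combination theorem for Anosov subgroups,'' {\em Math. Z.} {\bf 293}(2019), 551--578.

\bibitem{Dun} M. J. Dunwoody, ``The accessibility of finitely presented groups,'' {\em Invent. Math.} {\bf 81}(1985), 449--457.

\bibitem{ER} P. Evans and J. M. Riestenberg, ``Transverse spheres in flag manifolds,'' preprint, arXiv:2507.19306.

\bibitem{Gab} D. Gabai, ``Convergence groups are Fuchsian groups,'' {\em Ann. of Math.} {\bf 136}(1992), 447--510.

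\bibitem{GW} O. Guichard and A. Wienhard, ``Anosov representations: domains of discontinuity and applications,'' {\em Invent. Math.} {\bf 190}(2012), 357--438.

\bibitem{Lab} F. Labourie, ``Anosov flows, surface groups and curves in projective space,'' {\em Invent. Math.} {\bf 165}(2006), 51--114.

\bibitem{Lus} G. Lusztig, ``Total positivity in reductive groups,'' in {\em Lie theory and geometry}, Progr. Math. {\bf 123}, Birkh\"auser, 1994, 531--568.

\bibitem{Pin} A. Pinkus, {\em Totally positive matrices}, Cambridge Tracts in Math. {\bf 181}, Cambridge University Press, 2010.

\bibitem{Tso} K. Tsouvalas, ``On Borel Anosov representations in even dimensions,'' {\em Comment. Math. Helv.} {\bf 95}(2020), 749--763.

\bibitem{Wolf} M. Wolf, ``The Weil--Petersson Hessian of length on Teichm\"uller space,'' {\em J. Differential Geom.} {\bf 91}(2012), 129--169.

\bibitem{Wolp} S. Wolpert, ``Geodesic length functions and the Nielsen problem,'' {\em J. Differential Geom.} {\bf 25}(1987), 275--296.

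\bibitem{YZ} Z. Yao and J. Zhang, ``Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}_{3k}\R$,'' preprint, arXiv:2609.12809.

\end{thebibliography}
\end{document}
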